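\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\phi}{\varphi}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T^3}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathcal Q}
\newcommand{\hv}{\hat v}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Av}[1]{\Big\langle #1\Big\rangle}
\newcommand{\II}[1]{\big[\!\big[#1\big]\!\big]}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cas}{cas}

\begin{document}

\title{Derivation of the Lee--Huang--Yang Condensate Dynamics for a Bose Mixture in a Large Volume}
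\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In a mixture of two Bose gases the mean-field forces can cancel. The condensate is then expected to be driven by the zero-point energy of its Bogoliubov excitations. This is the basis of the theory of quantum droplets. We derive such a dynamics from the many-body Schr\"odinger equation in three dimensions. The gas has high density $\rho$ and volume $\rho^{3/2}$, and it is followed for times of order $\rho$. Our first main result is that a condensate with the correct initial energy evolves by a nonlinear Schr\"odinger equation whose nonlinearity contains the derivative of the Bogoliubov energy density, as long as the solution is smooth and has no zeros. Our second main result is that a subsequent short range limit gives Petrov's extended Gross--Pitaevskii equation, with the Lee--Huang--Yang term $|\phi|^3\phi$ and either sign of the cubic term. The proof uses weights that saturate at a threshold, an idea taken from the work of Petrat, Pickl and Soffer. We apply them to each local Bogoliubov mode separately and obtain a virial identity that determines the pressure of the quantum fluctuations.
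\end{abstract}

\noindent\textbf{MSC class:} 35Q40, 35Q55, 81V70, 82C10

\section{Introduction}

The Hartree and Gross--Pitaevskii equations have been derived from many-body quantum dynamics in many settings, see for instance \cite{ESY,Pickl}, and \cite{MO} for mixtures. The next term in the energy of a Bose gas is the zero-point energy of the Bogoliubov excitations. For a dilute gas it is given by the formula of Lee, Huang and Yang \cite{LHY}, which is now a theorem \cite{GS,YY,FS}. Usually this term is a small correction.

Petrov \cite{Petrov} observed that it can be of leading order in a mixture of two species, if the attraction between the species balances the repulsion within each of them. He proposed the equation
\begin{equation}\label{petrov}
i\partial_t\phi=-\Delta\phi+\delta|\phi|^2\phi+\frac{\sqrt2}{3\pi^2}\,g^{5/2}|\phi|^3\phi ,
\end{equation}
in which the last term is the derivative of the Lee--Huang--Yang energy. For $\delta<0$ it describes self-bound droplets, which have since been observed \cite{Cabrera,Semeghini}. Behind \eqref{petrov} is the hypothesis that the excitations stay in their local ground state while the condensate moves. To our knowledge, it has been an open problem to derive an equation of this kind from the $N$-body dynamics.

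The closest earlier results are of two types. On the static side, Lieb and Solovej \cite{LS,Solovej} proved Dyson's conjecture \cite{Dyson} on the ground state energy of the two-component charged Bose gas. There, too, the kinetic energy of the condensate balances a Bogoliubov energy, and our scaling is the short range analogue of Dyson's. On the dynamical side, fluctuations around a given Hartree or Gross--Pitaevskii solution are well understood at fixed volume \cite{BPPS,COS,BBM}. For coupling constant $\rho^{-1}$, high density $\rho$ and large volume $\Lambda$, a regime introduced in \cite{DN}, Petrat, Pickl and Soffer \cite{PPS} controlled all moments of the number of excitations for $\Lambda\le\rho^{1-\epsilon}$, improving on \cite{DFPP}. More recent work adds an impurity \cite{LPS}, or derives the Hartree equation with the thermodynamic limit taken first \cite{Iter}. In all these dynamical results the excitations do not affect the condensate at leading order. Higher order nonlinearities also arise from three-body potentials \cite{TV}, which is a different mechanism.

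The Bogoliubov energy per particle is of order $\rho^{-1}$. It competes with the kinetic energy of the condensate in a box of side $\rho^{1/2}$, and it acts over times of order $\rho$. We work on these scales. Theorem~\ref{main} shows that condensation persists and identifies the equation for the condensate. Theorem~\ref{droplet} obtains \eqref{petrov} by sending the range of the interaction to zero afterwards. The results hold on the torus, for a class of soft potentials, and while the solution has no zeros. We do not obtain a rate of convergence.

The idea that we take from \cite{PPS}, where it builds on \cite{Pickl,DFPP}, is to measure excitations with a weight that is constant beyond a threshold. The cubic terms of the dynamics then have to be estimated only below the threshold. In \cite{PPS} the weight is a function of the total number of excitations, and the threshold is $\rho$. Here that number is already of order $\Lambda\gg\rho$ at time zero. We therefore put a saturating weight on each mode of a windowed Fourier transform. Below the threshold the mode behaves as a harmonic oscillator and obeys a virial identity. Above the threshold, its contribution to the stress is dominated by its energy. Together these facts show that the time averaged stress differs from the Bogoliubov pressure by an amount that is \emph{linear} in the excess energy, which closes a Gronwall estimate.

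The Gronwall functional is a modulated energy in the sense of \cite{Brenier}; see \cite{Serfaty,GP} for its use in many-body problems. A virial theorem also identifies the pressure in the conditional derivation of the Euler equations in \cite{NY}. The use of density and current modes as Bogoliubov variables goes back to \cite{BZ}.

Section~\ref{results} contains the model and the theorems. In Section~\ref{modulated} we compute the derivative of the modulated energy and estimate the fluctuations of the density. The weights are chosen in Section~\ref{weights}, where we prove the key Lemma~\ref{key}. It is applied to the energy and the stress in Section~\ref{pressure}. The theorems are proved in Section~\ref{proofs}.

\section{Main Results}\label{results}

\subsection{The Mixture in a Large Volume}

We label the two species by numbers $\sigma_+>0>\sigma_-$ with $\sigma_+\sigma_-=-1$. For $\sigma\in\Sigma=\{\sigma_+,\sigma_-\}$ we then have
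\begin{equation}\label{sigma}
\sigma^2=1+\tau\sigma,\qquad \tau=\sigma_++\sigma_- .
\end{equation}
Consider $N$ bosons in a periodic box of side $L$, with density $\rho=N/L^3$ and pair potential
\[
\big(\rho^{-1}\sigma_i\sigma_j+\lambda\rho^{-2}\big)\,v(x_i-x_j),\qquad\lambda\ge0 .
\]
To leading order the three couplings satisfy $g_{+-}=-\sqrt{g_{++}g_{--}}$. This is the balance considered in \cite{Petrov}, and $\lambda$ measures the detuning from it. We choose
\[
\rho=L^2,\qquad N=L^5 ,
\]
and measure lengths in units of $L$ and times in units of $L^2$. With $\T=\R^3/\mathbb Z^3$, the Hamiltonian on the symmetric subspace of $L^2((\T\times\Sigma)^N)$ becomes
\begin{equation}\label{H}
H_N=-\sum_{j=1}^N\Delta_j+\frac12\sum_{i,j=1}^N\Big(\sigma_i\sigma_j+\frac\lambda\rho\Big)v_L(x_i-x_j),
\qquad v_L(x)=\frac1{L^3}\sum_{k\in2\pi\mathbb Z^3}\hv(k/L)e^{ikx}.
\end{equation}
We have included the terms $i=j$. They are constant once the two conserved populations are fixed.

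\begin{assumption}\label{ass}
The function $\hv\in C^2(\R^3)$ is even and, with $\av p=(1+p^2)^{1/2}$,
\[
0<\hv(p)\le C\av p^{-8},\qquad |\nabla\hv(p)|+|\nabla^2\hv(p)|\le C\av p^{-1}\hv(p).
\]
\end{assumption}

An example is $\hv(p)=(1+p^2)^{-4}$, for which $v$ is positive and decays exponentially. We write $g=\hv(0)$ and $d'p=(2\pi)^{-3}dp$. The Bogoliubov dispersion relation and energy density at relative density $m\ge0$ are
\begin{equation}\label{e}
\omega_m(p)=\sqrt{p^4+2mp^2\hv(p)},\qquad \varepsilon_m(p)=\tfrac12\big(\omega_m(p)-p^2\big),\qquad e(m)=\int\varepsilon_m(p)\,d'p .
\end{equation}
We have $0\le\varepsilon_m\le m\hv/2$, and $e$ is smooth on $(0,\infty)$.

\subsection{The Dynamics of the Condensate}

The effective equation and its energy are
\begin{gather}
i\partial_t\phi_t=-\Delta\phi_t+\lambda g|\phi_t|^2\phi_t+e'(|\phi_t|^2)\phi_t ,\label{NLS}\\
\mathcal E(\phi)=\int_{\T}|\nabla\phi|^2+\frac{\lambda g}2|\phi|^4+e(|\phi|^2).\nonumber
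\end{gather}
Let $\Psi_N^t=e^{-itH_N}\Psi_N^0$. We denote by $\gamma_N^t$ the reduced density matrix of the position of one particle. It acts on $L^2(\T)$ and has trace one.

\begin{definition}
A sequence of normalized states $\Psi_N^0$ is well prepared for $\phi_0$ if
\[
\Tr\big|\gamma_N^0-|\phi_0\rangle\langle\phi_0|\big|\to0\qquad\text{and}\qquad
\limsup_{N\to\infty}N^{-1}\av{\Psi_N^0,H_N\Psi_N^0}\le\mathcal E(\phi_0).
\]
\end{definition}

\begin{proposition}\label{trial}
Under Assumption~\ref{ass}, well prepared states exist for every normalized $\phi_0\in C^\infty(\T)$ without zeros.
\end{proposition}

\begin{theorem}\label{main}
Let Assumption~\ref{ass} hold and let $\lambda\ge0$. Let $\phi\in C^\infty([0,T]\times\T)$ be a normalized solution of \eqref{NLS} without zeros, and let $\Psi_N^0$ be well prepared for $\phi_0$. Then
\[
\lim_{N\to\infty}\ \sup_{0\le t\le T}\Tr\big|\gamma_N^t-|\phi_t\rangle\langle\phi_t|\big|=0 .
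\]
\end{theorem}

Both statements are proved in Section~\ref{proofs}.

\begin{remark}
~
\begin{itemize}
\item[(a)] Hartree theory predicts \eqref{NLS} without the last term. Since $e$ is strictly concave, that term is not a phase.
\item[(b)] Both species condense in $\phi_t$. The term $k=0$ of the interaction forces $N^{-1}\sum_j\sigma_j\to0$, which fixes the ratio of the populations.
\item[(c)] Neither $\phi_0$ nor $T$ has to be small. Every smooth $\phi_0$ without zeros has a solution as in the theorem on some time interval, by the local theory in $H^2(\T)$. The proof uses the velocity field of $\phi_t$ and does not cover vortices.
\item[(d)] Uncorrelated product states are not well prepared. Their excess energy is of the same order as $Ne$, and we do not expect \eqref{NLS} to describe them.
\end{itemize}
\end{remark}

\subsection{The Droplet Equation}

The function $e$ depends on all of $\hv$. It takes a universal form when the range $b$ of the potential is small compared with the healing length. Given $\delta\in\R$, set
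\begin{equation}\label{tuning}
\hv_b(p)=\hv(bp),\qquad g\lambda_b=\delta+\frac12\int\frac{\hv_b(p)^2}{p^2}\,d'p .
\end{equation}
The integral is the second Born correction to the scattering lengths. For small $b>0$ we have $\lambda_b>0$, and $\hv_b$ satisfies Assumption~\ref{ass}.

\begin{theorem}\label{droplet}
Let Assumption~\ref{ass} hold and let $\delta\in\R$. Let $\phi\in C^\infty([0,T]\times\T)$ be a normalized solution of \eqref{petrov} without zeros. For each small $b$, let $\gamma^t_{N,b}$ come from the Hamiltonian \eqref{H} with $(\hv_b,\lambda_b)$ and from states that are well prepared for $\phi_0$ with these parameters. Then
\[
\lim_{b\to0}\ \limsup_{N\to\infty}\ \sup_{0\le t\le T}\Tr\big|\gamma_{N,b}^t-|\phi_t\rangle\langle\phi_t|\big|=0 .
\]
\end{theorem}

\section{The Modulated Energy}\label{modulated}

Until the end of the proof of Theorem~\ref{main} we assume its hypotheses. We write $\Psi=\Psi_N^t$ and $\av O=\av{\Psi,O\Psi}$. Constants may depend on $v,\lambda,\sigma_\pm,\phi,T$, and all estimates are uniform in $t\le T$. The symbol $o_N(1)$ denotes a term that vanishes as $N\to\infty$ with all other parameters fixed.

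We may replace $\Psi_N^0$ by its normalized spectral projection onto $H_N\le E_N$, with $E_N$ so large that the norm of the change is at most $1/N$. This does not raise the energy, and it justifies the differentiations below.

\subsection{The Time Derivative}

For a real measure $\alpha$ on $\T$ let $\hat\alpha(k)=\int e^{-ikx}d\alpha$. Define
\[
\Q(\alpha)=\frac12\sum_k\hv(k/L)|\hat\alpha(k)|^2,\quad
\mathsf v=\hv(-i\nabla/L),\quad
\mu=\frac1N\sum_j\delta_{x_j},\quad S=\frac{\sqrt\rho}N\sum_j\sigma_j\delta_{x_j}.
\]
Then $H_N=-\sum_j\Delta_j+N\Q(S)+N\lambda\Q(\mu)$, and conservation of energy gives
\begin{equation}\label{apriori}
\|\nabla_1\Psi\|^2+\av{\Q(S)}+\lambda\av{\Q(\mu)}\le C .
\end{equation}
Let
\[
n=|\phi|^2,\qquad A=\nabla\phi/\phi,\qquad u=2\Im A,\qquad D=\nabla-A .
\]
The matrices $\nabla A$ and $\nabla u$ are symmetric, and $\partial_tn+\dv(nu)=0$. The derivative of $\Q(\alpha)$ when $\alpha$ is transported by $u$ is
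\[
\mathcal T(\alpha)=\int u\cdot\nabla\mathsf v\alpha\;d\alpha .
\]

Integrating $|\nabla\log\hv|\le C\av p^{-1}$ along segments gives
\begin{equation}\label{temperate}
\hv(p)\le C\av{p-q}^C\hv(q).
\end{equation}
Hence, by the Schur test, for smooth $f$ and any $j\ge0$,
\begin{equation}\label{schur}
\sum_{k,k'}|\hat\alpha(k)||\hat\alpha(k')||\hat f(k-k')|\av{k-k'}^j\,\hv(k/L)\le C_{f,j}\,\Q(\alpha).
\end{equation}

\begin{lemma}\label{commutator}
Let $c(p)$ be the Jacobi matrix of $p\hv(p)$. Then $|\mathcal T(\alpha)|\le C\Q(\alpha)$, and
\[
\mathcal T(\alpha)=-\frac12\sum_{k,k'}\overline{\hat\alpha(k)}\hat\alpha(k')\,\widehat{\nabla u}(k-k'):c(k/L)+O(L^{-1})\Q(\alpha).
\]
\end{lemma}

\begin{proof}
Put $q=k/L$ and $q'=k'/L$. Averaging the Fourier series of $\mathcal T(\alpha)$ with its complex conjugate gives
\[
\mathcal T(\alpha)=\frac12\sum_{k,k'}\overline{\hat\alpha(k)}\hat\alpha(k')\;iL\,\hat u(k-k')\cdot\big(q'\hv(q')-q\hv(q)\big).
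\]
By Assumption~\ref{ass}, $|c|+|\nabla c|\le C\hv$. Expand the last factor around $q$ and use \eqref{temperate} and \eqref{schur}.
\end{proof}

\begin{definition}
Let $\wp(m)=me'(m)-e(m)$ be the Bogoliubov pressure. We define the energy and the stress relative to $\phi$ by
\[
\mathcal F=\|D_1\Psi\|^2+\av{\Q(S)},\qquad
\mathcal S=-2\av{D_1\Psi,\nabla u(x_1)D_1\Psi}+\av{\mathcal T(S)}.
\]
We also set
\[
\mathcal L_e=\int e(n)+\Av{\int e'(n)\,d(\mu-n)},\qquad
\mathcal L_\wp=\int\wp(n)\dv u+\Av{\int\wp'(n)\dv u\,d(\mu-n)}.
\]
With $\mathcal M=\lambda\av{\Q(\mu-n)}\ge0$, the modulated energy is $\mathcal R=\mathcal F-\mathcal L_e+\mathcal M$.
\end{definition}

\begin{lemma}\label{derivative}
We have $\mathcal R(0)\le o_N(1)$ and $\dot{\mathcal R}\le\mathcal S+\mathcal L_\wp+C\mathcal M+o_N(1)$.
\end{lemma}

\begin{proof}
At $t=0$, condensation and \eqref{apriori} imply that the expectations of first order one-body differential operators with smooth coefficients converge to their values in $\phi_0$. Therefore
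\[
\|D_1\Psi\|^2=\|\nabla_1\Psi\|^2-\|\nabla\phi_0\|^2+o_N(1),\qquad
\av{\Q(\mu-n)}=\av{\Q(\mu)}-\frac g2\int n^2+o_N(1).
\]
This gives $\mathcal R(0)=N^{-1}\av{H_N}-\mathcal E(\phi_0)+o_N(1)$.

Let $h=-\Delta+\lambda gn+e'(n)$ and
\[
\mathcal W=\Q(S)+\lambda\Q(\mu-n)-\int e'(n)\,d\mu ,
\]
so that $\mathcal R=\|D_1\Psi\|^2+\av{\mathcal W}+\int\wp(n)$. Up to a scalar,
\[
H_N=\sum_j\big(h_j+r_L(x_j)\big)+N\mathcal W,
\]
where $r_L=\lambda(\mathsf v-g)n$ is $O(L^{-1})$ in $C^1$. Since $D=\phi\nabla\phi^{-1}$ and $\phi^{-1}(i\partial_t-h)\phi=i\partial_t+\Delta+2A\cdot\nabla$, we find
\[
(i\partial_t-H_N)D_j\Psi=-2\nabla A(x_j)D_j\Psi+\big(N\nabla_j\mathcal W+\nabla r_L(x_j)\big)\Psi .
\]
By symmetry it follows that
\[
\frac d{dt}\|D_1\Psi\|^2=-2\av{D_1\Psi,\nabla u\,D_1\Psi}-2\sum_j\Im\av{(\nabla_j\mathcal W)\Psi,D_j\Psi}+O(L^{-1}).
\]
Let $\mathcal D=\partial_t+\sum_ju(x_j)\cdot\nabla_j$. For any real multiplication operator $G$ the continuity equation gives
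\begin{equation}\label{continuity}
\frac d{dt}\av G=\av{\mathcal DG}+2\sum_j\Im\av{(\nabla_jG)\Psi,D_j\Psi}.
\end{equation}
For $G=\mathcal W$ the two sums over $j$ cancel. Both $\alpha=S$ and $\alpha=\mu-n$ satisfy $\mathcal D\alpha=-\dv(u\alpha)$, and $\wp'(n)=ne''(n)$. Hence
\[
\mathcal D\mathcal W=\mathcal T(S)+\lambda\mathcal T(\mu-n)+\int\wp'(n)\dv u\,d\mu,\qquad
\frac d{dt}\int\wp(n)=\int\big(\wp(n)-n\wp'(n)\big)\dv u .
\]
Adding these terms and applying Lemma~\ref{commutator} to $\mu-n$ proves the claim.
\end{proof}

\subsection{Estimating the Depletion and the Local Density}

The quantity $\|D_1\Psi\|^2$ is of order one, because it contains the kinetic energy of the Bogoliubov pairs. These have momenta of order $L$. We shall show that the remaining part
\[
\kappa=\|\Pi_1D_1\Psi\|^2,\qquad \Pi=\mathbf 1\big(|{-i\nabla}|\le\sqrt L\big),
\]
tends to zero. Let $q^\phi=1-|\phi\rangle\langle\phi|$.

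For a real $\psi\in C_c^\infty(B_1)$ and $\ell\ge1$ write $\psi_\ell=\ell^{-3/2}\psi(\cdot/\ell)$. We fix one even $\psi$ with $\|\psi\|_2=1$ and call the resulting window $\chi=\psi_\ell$. For $X\in\T$ we use the microscopic coordinates $y_j=L(x_j-X)$. An expression $h(y_j)$ always means $\sum_{a\in\mathbb Z^3}h(L(x_j-X+a))$. Define
\[
\bar m(X)=\rho^{-1}\sum_j\chi^2(y_j),\qquad
\mathcal G=\Av{\int(\bar m-n)\tanh(\bar m-n)\,dX}\in[0,2].
\]

\begin{lemma}\label{density}
We have $\|q_1^\phi\Psi\|^2\le C\kappa+o_N(1)$. For every $0<r<1/2$,
\[
\mathcal G(t)\le Cr\,\kappa(t)+C_r\int_0^t\kappa+o_N(1),
\]
where $C$ and $C_r$ do not depend on $\ell$.
\end{lemma}

\begin{proof}
\textbf{Translations.} Let $F=\Psi/\phi(x_1)$, so that $\nabla_1F=\phi^{-1}D_1\Psi$. Let $F_y$ be its translate by $y$ in $x_1$, and let $F_{\rm av}=\int F\,dx_1$. Let $\Pi'$ project onto momenta at most $\sqrt L/2$. Then $\|(1-\Pi_1')F\|\le CL^{-1/2}$. Since $\phi^{-1}$ is smooth, $\|\Pi'\phi^{-1}(1-\Pi)\|=o_N(1)$, and so $\|\Pi'_1\nabla_1F\|\le C\sqrt\kappa+o_N(1)$. It follows that
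\begin{equation}\label{translate}
\|F-F_y\|\le C|y|\sqrt\kappa+o_N(1),\qquad\|F-F_{\rm av}\|\le C\sqrt\kappa+o_N(1).
\end{equation}
The first claim follows from $\|q_1^\phi\Psi\|\le\|\phi(x_1)(F-F_{\rm av})\|$.

\textbf{Smooth test functions.} Uniformly for real $h$ in bounded subsets of $C^2(\T)$, at time $t$,
\begin{equation}\label{macro}
\Av{\Big(\int h\,d(\mu-n)\Big)^2}\le C_h\int_0^t\kappa+o_N(1).
\end{equation}
To see this, solve $(\partial_{t'}+u\cdot\nabla)h_{t'}=0$ with $h_t=h$, and put $G=\int h_{t'}\,d(\mu-n)$. Then $\mathcal DG=0$, and by \eqref{continuity} the derivative of $\av{G^2}$ is $4\Im\av{G\nabla h_{t'}(x_1)\Psi,D_1\Psi}$. The left vector is bounded in $H^1$ in the variable $x_1$. We may thus insert $\Pi_1$ at the cost $O(L^{-1/2})$, and the derivative is at most $C_h\av{G^2}+\kappa+o_N(1)$. At time zero, expanding the square gives $\av{G^2}\le C_h(\|q_1^\phi\Psi\|+N^{-1})=o_N(1)$. Gronwall's lemma gives \eqref{macro}.

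\textbf{The local density.} Now let $G$ be the convolution of $\tanh(\bar m-n)$ with $L^3\chi^2(L\,\cdot)$. It is a function on $\T$ that depends on the configuration. We have
\[
|G|\le1,\qquad\av{\|G\|_2^2}\le\mathcal G,\qquad\mathcal G=\Av{\int G\,d(\mu-n)}+o_N(1).
\]
Take an even mollifier $\zeta_r\ge0$ supported in $B_r$, and put $G_r=n^{-1}\zeta_r*(nG)$. Applying \eqref{macro} to the functions $\zeta_r(\cdot-X)/n$ gives
\[
\Av{\int G_r\,d(\mu-n)}\le\tfrac14\mathcal G+C_r\int_0^t\kappa+o_N(1).
\]
Since $\int(G-G_r)n=0$, it remains to estimate $\av{(G-G_r)(x_1)}$. Omitting particle $1$ from $\bar m$ changes $G$ by $O(\rho^{-1})$. Call the new function $G^1$. Up to $o_N(1)$ the expectation equals
\[
\int dy\,\zeta_r(y)\int(nG^1)(x_1)\big(|F|^2-|F_y|^2\big)\le C\sup_{|y|\le r}\|F-F_y\|\,\big(\|G^1F_{\rm av}\|+\|F-F_{\rm av}\|\big).
\]
We have $|F_{\rm av}|^2\le C\int|\Psi|^2dx_1$, so $\|G^1F_{\rm av}\|^2\le C\mathcal G+o_N(1)$. By \eqref{translate} the right side is at most $\frac14\mathcal G+Cr\kappa+o_N(1)$.
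\end{proof}

\section{Local Bogoliubov Theory}

Besides $\ell$ we use a momentum cutoff $P$, with $\mathcal P=\{P^{-1}\le|p|\le P\}$, and a threshold parameter $R$. From now on $o(1)$ denotes a term whose supremum over $t\le T$ vanishes when we take upper limits in the order
\begin{equation}\label{order}
N\to\infty,\qquad R\to\infty,\qquad\ell\to\infty,\qquad P\to\infty .
\end{equation}
Constants that multiply negative powers of $\rho$ or $L$ may depend on $R,\ell,P$.

\subsection{The Local Modes}

We write $\II G$ for the integral of $G$ over $X\in\T$ and over all configurations, including the sum over species. We put $\E\,G=\II{G|\Psi|^2}$ and $\partial_j=L^{-1}\nabla_j$.

\begin{definition}
For a function $h$ on $\R^3$ and a family $\Xi=(\Xi_j)$ of $\mathbb C^3$-valued wave functions, let
\[
\nu(h)=\frac1\rho\sum_j\sigma_j^2h(y_j),\qquad
s(h)=\frac1{\sqrt\rho}\sum_j\sigma_jh(y_j),\qquad
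Z^\Xi(h)=\frac1{L\sqrt\rho}\sum_j\sigma_jh(y_j)\Xi_j .
\]
For vector-valued $h$ the last product is a scalar product. We write $Z$ when $\Xi_j=\nabla_j\Psi$. With $\cas=\cos+\sin$ and $f_p(y)=\chi(y)\cas(p\cdot y)$, set
\[
m=\nu(\chi^2),\qquad s=s(f_p),\qquad z=Z^{D\Psi}(f_{-p}),\qquad z^>=Z^{(1-\Pi)D\Psi}(f_{-p}).
\]
\end{definition}

Thus $m$ is the local density, and $s$ is the amplitude of the mode $(X,p)$. Note that $\int f_p^2=1$, because $\chi$ is even. We also need the potential $\Phi(y)=(\mathsf vS)(X+y/L)$. Two elementary identities are
\begin{equation}\label{basic}
s(h)=\sum_k\hat S(k)e^{ikX}\hat h(-k/L),\qquad
\II{\textstyle\sum_jh(y_j)|L^{-1}\Xi_j|^2}=\frac1N\sum_j\|\Xi_j\|^2\int h .
\end{equation}
The first one and \eqref{temperate} give $\E\,s(h)^2\le C_h$ for $h\in C_c^\infty$. By \eqref{sigma} we conclude that
\begin{equation}\label{mm}
\E|m-\bar m|=O(\rho^{-1/2}).
\end{equation}
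For $0\le\eta\le1$ let
\[
M=1+2\eta\nabla u(X),\qquad \tilde v=\hv(p)+\eta\,\nabla u(X):c(p).
\]

\begin{lemma}\label{potential}
For every configuration, and for $h_p=\psi_\ell\cas(\pm p\,\cdot)$ with any real $\psi\in C_c^\infty(B_1)$,
\begin{align}
\Big|\Q(S)-\eta\mathcal T(S)-\frac12\int dX\!\int d'p\;\tilde v\,s^2\Big|&\le C(\ell^{-1}+\ell/L)\,\Q(S),\label{P1}\\
\int dX\int_{\mathcal P}d'p\;s(h_p)^2&\le C_{P,\psi}\,\Q(S),\label{P2}\\
\int dX\int_{\mathcal P}d'p\;\Big|\int\nabla f_p\cdot\nabla\Phi\,dy-p^2\hv(p)\,s\Big|^2&\le C_P\,\ell^{-2}\Q(S).\label{P3}
\end{align}
\end{lemma}

\begin{proof}
The symbol $\tilde v$ is a sum of terms $b(X)c_0(p)$, with $b$ smooth, $c_0$ even and $|c_0|+|\nabla c_0|\le C\hv$. Since $s(f_p)^2+s(f_{-p})^2=2|s(\chi e^{-ip\cdot})|^2$, we have
\[
\int dX\!\int d'p\;b\,c_0\,s^2=\sum_{k,k'}\overline{\hat S(k)}\hat S(k')\,\hat b(k-k')\int c_0(p)\hat\chi(p-q)\hat\chi(p-q')\,d'p ,
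\]
where $q=k/L$ and $q'=k'/L$. By \eqref{temperate} and Cauchy--Schwarz, replacing $c_0(p)$ by $c_0(q)$ changes the last integral by at most $C\hv(q)/\ell$. After this replacement it equals $c_0(q)(1+O(\ell|k-k'|/L))$. Now \eqref{P1} follows from \eqref{schur} and Lemma~\ref{commutator}.

For \eqref{P2} use \eqref{basic} and Parseval's identity in $X$, together with
\[
|\hat h_p(q)|\le\sum_\pm|\widehat{\psi_\ell}(q\pm p)|,\qquad 1\le C_P\,\hv(q)\av{q\pm p}^C\quad(p\in\mathcal P).
\]
In \eqref{P3} the Fourier coefficients carry the additional factor $q^2\hv(q)-p^2\hv(p)$. It is bounded by $C|q\pm p|$ for both signs, and this gains $\ell^{-2}$.
\end{proof}

\subsection{Choice of the Weight Functions}\label{weights}

We need one weight for the local density and one for the mode amplitude. Let
\[
I=[\tfrac12\min n,\,2\max n],\qquad I'=[\tfrac14\min n,\,4\max n],
\]
with the extrema taken over $[0,T]\times\T$. Put $h_0(y)=\av y^{-4}$ and $K=\sum_jh_0(y_j)|\partial_j\Psi|^2$. All derivatives of $h_0$ are bounded by multiples of $h_0$, and
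\begin{equation}\label{K}
\E\,\nu(h_0)+\II K\le C,\qquad\sum_jh_0(y_j)|\partial_j\Psi|\le C\sqrt{\rho\,\nu(h_0)K}.
\end{equation}
The distance of the local density from a constant is measured by
\[
\mathsf d=\sup\Big\{\Big|\nu(h)-m\int h\Big|:\ h\in C_c^1(B_{2\ell}),\ \|h\|_{C^1}\le1\Big\}.
\]

\begin{lemma}\label{theta}
We have $\E\,\mathsf d=o_N(1)$. For each $\ell$ there is a weight $0\le\theta\le1$ with the following properties.
\begin{itemize}
\item[(a)] It is a smooth compactly supported function, independent of $N$, of $\nu(h_0)$, $m$ and finitely many $\nu(h_i)$ with $h_i\in C_c^\infty$.
\item[(b)] On its support, $\nu(h_0)\le2\ell$, $m\in I'$ and $\mathsf d\le1/\ell$.
\item[(c)] $\E\,(1-\theta)\mathbf 1_I(m)\le C/\ell+o_N(1)$.
\item[(d)] On its support, for $h_p$ as in Lemma~\ref{potential} and any $\Xi$,
\begin{equation}\label{bessel}
\int_{\mathcal P}|Z^\Xi(h_p)|^2\,d'p\le m\,(1+C_P/\ell)\sum_j\psi_\ell(y_j)^2|L^{-1}\Xi_j|^2 .
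\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
For real $h\in C_c^\infty$ write $h-\chi^2\int h=\dv Y$ with $Y\in C_c^\infty$, and put $G=\nu(\dv Y)=\nu(h)-m\int h$. Integration by parts, the bound $|\partial_jG|\le C/\rho$ and \eqref{K} give
\[
\E\,G\tanh G=-\rho^{-1}\sum_j\II{\sigma_j^2\,Y(y_j)\cdot\partial_j(|\Psi|^2\tanh G)}=O(\rho^{-1/2}).
\]
Hence $\E|G|=o_N(1)$. By the Arzel\`a--Ascoli theorem, for each $\epsilon>0$ there are finitely many $h_i\in C_c^\infty(B_{2\ell})$ such that
\[
\mathsf d\le\max_i\Big|\nu(h_i)-m\int h_i\Big|+\epsilon\,\nu(h_0).
\]
This proves $\E\,\mathsf d=o_N(1)$.

Now take $\epsilon=(2\ell)^{-2}$. Let $\theta$ be a product of smooth cutoffs that equals one if $\nu(h_0)\le\ell$, $m\in I$ and the above maximum is at most $(4\ell)^{-1}$. Let it be supported where $\nu(h_0)\le2\ell$, $m\in I'$ and the maximum is at most $(2\ell)^{-1}$. Then (a) and (b) hold, and (c) is Markov's inequality.

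For (d), take $b$ normalized in $L^2(\mathcal P,d'p)$ and let $F(y)=\int b(p)\cas(\pm p\cdot y)\,d'p$. Then $\|F\|_2=1$ by Plancherel's theorem, and $\|F\|_{C^1}\le C_P$. Testing $\nu$ with $|F|^2$ times a cutoff between $B_\ell$ and $B_{2\ell}$ gives
\[
\rho^{-1}\sum_{|y_j|\le\ell}\sigma_j^2|F(y_j)|^2\le m+C_P\mathsf d .
\]
Cauchy--Schwarz in $j$ and duality in $b$ yield \eqref{bessel}, one component at a time.
\end{proof}

\begin{definition}
Fix a smooth $w_1:[0,\infty)\to[0,1]$ that equals one on $[0,1]$ and zero on $[2,\infty)$. For $R\ge1$ let
\[
w=w_1\big(R^{-1}\log(1+s^2)\big),\qquad\beta(s)=s\,w .
\]
\end{definition}

The primitive of $\beta$ is $s^2/2$ up to a threshold and is constant for large $|s|$. It plays the role of the weight in \cite{PPS}. The function $\beta$ is smooth with compact support, and
\begin{equation}\label{w}
|\beta|\le|s|,\qquad|\beta'-w|+|\beta''|\le C/R,\qquad 1-w\le s^2/R .
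\end{equation}
The next lemma states that each mode, below the thresholds, satisfies the commutation relation and the virial theorem of a Bogoliubov oscillator.

\begin{lemma}\label{key}
Let $a(t,X,p,m)$ be real and smooth in $(t,m)$, with $a$ and these derivatives continuous on $[0,T]\times\T\times\mathcal P\times(0,\infty)$. Set
\begin{align*}
\mathsf U&=2s\Re(\overline\Psi z)-p\,(s^2-m)|\Psi|^2,\\
\mathsf V&=2|p\cdot z|^2-2p^2s\Re(\overline\Psi\,p\cdot z)-mp^2\hv(p)s^2|\Psi|^2 .
\end{align*}
Then
\begin{equation}\label{UV}
\int_{\mathcal P}\II{a\theta w\,\mathsf U}\,d'p=o(1),\qquad
\int_0^t\!\int_{\mathcal P}\II{a\theta w\,\mathsf V}\,d'p\,dt'=o(1).
\end{equation}
The first statement also holds with $z^>$ in place of $z$.
\end{lemma}

\begin{proof}
Let $\Theta=a\theta$ and $f=f_p$. Then $|\Theta|\le C_P\theta$, and Lemma~\ref{theta}(a) gives
\begin{equation}\label{dtheta}
|\partial_j\Theta|\le C\rho^{-1}h_0(y_j),\qquad
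|\partial_i\partial_j\Theta|\le C\rho^{-1}\delta_{ij}h_0(y_j)+C\rho^{-2}h_0(y_i)h_0(y_j).
\end{equation}
All terms below are supported where $\nu(h_0)\le2\ell$.

\textbf{Replacements.} We shall use
\begin{equation}\label{windows}
\nabla f_p\simeq pf_{-p},\qquad\nabla f_{-p}\simeq-pf_p,\qquad\Delta f_p\simeq-p^2f_p,\qquad\nabla\Delta f_p\simeq-p^2pf_{-p}.
\end{equation}
Here $\simeq$ means equality up to a finite sum of functions $h_p$ as in Lemma~\ref{potential}, with coefficients bounded by $C_P/\ell$. By \eqref{P2}, \eqref{bessel} and \eqref{basic}, the functions $s(h_p)\Psi$ and $\sqrt\theta Z^\Xi(h_p)$ are bounded in the norm $(\int_{\mathcal P}\II{|\cdot|^2}d'p)^{1/2}$. The bound is uniform in $N,R,\ell$ whenever $\|\Xi_j\|\le C$.

In expressions that are at most quadratic in these functions, the replacements \eqref{windows} therefore cost $C_P/\ell$. Likewise, by \eqref{w}, replacing $\beta'$ by $w$ and $\beta''$ by zero costs $C_{P,\ell}/R$. Finally, $A(x_j)=A(X)+O(\ell/L)$ in the window and $\sqrt\rho=L$, so
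\[
|Z(f_{-p})-z|\le CL^{-1}\big(|s(f_{-p})|+\nu(h_0)\big)|\Psi| .
\]
Thus we may replace $Z(f_{-p})$ by $z$.

\textbf{The identity for $\mathsf U$.} The integral of $\sum_j\partial_j\big(\rho^{-1/2}\sigma_jf_{-p}(y_j)\Theta\beta(s)|\Psi|^2\big)$ vanishes. By \eqref{dtheta} this means
\[
\II{\Theta\big(\beta\,s(\nabla f_{-p})+\beta'\nu(f_{-p}\nabla f)\big)|\Psi|^2+2\Theta\beta\Re\big(\overline\Psi Z(f_{-p})\big)}=O(\rho^{-1/2}).
\]
We have $\nu(f_{-p}\nabla f)=mp+O(1/\ell)+O_{P,\ell}(\mathsf d)$ and $\E\,\mathsf d=o_N(1)$. The replacements give the first statement in \eqref{UV}.

To pass to $z^>$, let $\Xi_j=\Pi_jD_j\Psi$. We must show that $\int_{\mathcal P}\II{\Theta\beta\overline\Psi Z^\Xi(f_{-p})}d'p=o(1)$. Replace $f_{-p}$ by $|p|^{-2}p\cdot\nabla f$ and integrate by parts. For each $p$ this gives
\[
-|p|^{-2}\rho^{-1/2}\sum_j\II{\sigma_jf(y_j)\,p\cdot\partial_j\big(\Theta\beta\,\overline\Psi\,L^{-1}\Xi_j\big)}.
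\]
Apply Cauchy--Schwarz with \eqref{basic} and \eqref{K}. If the derivative falls on $\overline\Psi$, the result is $O(\rho^{-1/2})$. The same holds if it falls on $\Theta\beta$, since $|\partial_j(\Theta\beta)|\le C\rho^{-1/2}$. If it falls on $\Xi_j$, the result is $O(L^{-1/2})$, since $\|\partial_j\Xi_j\|\le L^{-1/2}\|\Xi_j\|$.

\textbf{The identity for $\mathsf V$.} Write $H_N=L^2(-\sum_j\partial_j^2+\mathcal V)$. Then
\[
\partial_j\mathcal V=\rho^{-1/2}\sigma_j\nabla\Phi(y_j)+\rho^{-1}\nabla\widetilde\Phi(y_j),\qquad\widetilde\Phi(y)=\lambda(\mathsf v\mu)(X+y/L).
\]
The embedding $H^4(B_\ell)\subset C^2$, the bound $\av q^8\hv(q)^2\le C\hv(q)$ and \eqref{apriori} give
\begin{equation}\label{field}
\E\,\|\nabla\Phi\|_{C^1(B_\ell)}^2+\E\,\|\nabla\widetilde\Phi\|_{C^1(B_\ell)}^2\le C_\ell .
\end{equation}
Consider the vector field $Y_j=\rho^{-1/2}\sigma_j\Theta\beta(s)\nabla f(y_j)$ on configuration space, and write $\dv Y=\sum_j\partial_j\cdot Y_j$. The local momentum balance of the Schr\"odinger equation reads
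\begin{align}
&L^{-2}\sum_j\Big(\frac d{dt}\Im\II{\overline\Psi\,Y_j\cdot\partial_j\Psi}-\Im\II{\overline\Psi\,\partial_tY_j\cdot\partial_j\Psi}\Big)\label{virial}\\
&\quad=2\Re\sum_{i,j}\II{\partial_iY_j:\overline{\partial_i\Psi}\otimes\partial_j\Psi}
+\Re\sum_j\II{\overline\Psi\,(\partial_j\dv Y)\cdot\partial_j\Psi}-\E\sum_jY_j\cdot\partial_j\mathcal V .\nonumber
\end{align}
By \eqref{K}, the time integral of the left side is $O(L^{-2})$. For the right side we first compute
\[
\dv Y=\Theta\beta\,s(\Delta f)+\Theta\beta'\nu(|\nabla f|^2)+\rho^{-1/2}\beta\sum_j\sigma_j\nabla f(y_j)\cdot\partial_j\Theta .
\]
Now we use that $\beta$ is bounded; this is where the saturation controls the cubic terms. With \eqref{dtheta} we obtain
\begin{align*}
\partial_iY_j&=\rho^{-1}\sigma_i\sigma_j\Theta\beta'\,\nabla f(y_i)\otimes\nabla f(y_j)
+O\big(\rho^{-1/2}\delta_{ij}h_0(y_j)+\rho^{-3/2}h_0(y_i)h_0(y_j)\big),\\
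\partial_j\dv Y&=\rho^{-1/2}\sigma_j\Theta\Big(\big(\beta's(\Delta f)+\beta''\nu(|\nabla f|^2)\big)\nabla f(y_j)+\beta\,\nabla\Delta f(y_j)\Big)\\
&\qquad+O\big(\rho^{-1}h_0(y_j)(1+|s(\Delta f)|)\big),\\
\sum_jY_j\cdot\partial_j\mathcal V&=\Theta\beta\,m\int\nabla f\cdot\nabla\Phi
+O_{R,\ell,P}\big(\theta\,\mathsf d\,\|\nabla\Phi\|_{C^1(B_\ell)}+\rho^{-1/2}\|\nabla\widetilde\Phi\|_{C^1(B_\ell)}\big).
\end{align*}
By \eqref{K} and \eqref{P2}, the errors in the first two formulas contribute $O(\rho^{-1/2})$ after integration over $p$. The error in the third contributes $o_N(1)$, by \eqref{field} and $\E\,\theta\mathsf d^2\le\E\,\mathsf d$. What remains of the right side of \eqref{virial} is the integral of $\Theta$ times
\begin{align*}
2\beta'|Z(\nabla f)|^2&+\Re\overline\Psi\Big(\big(\beta's(\Delta f)+\beta''\nu(|\nabla f|^2)\big)Z(\nabla f)+\beta Z(\nabla\Delta f)\Big)\\
&-\beta m|\Psi|^2\int\nabla f\cdot\nabla\Phi .
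\end{align*}
The replacements and \eqref{P3} turn this into $w\mathsf V$.
\end{proof}

\subsection{Energy and Pressure of the Fluctuations}\label{pressure}

\begin{lemma}\label{lower}
There is an $\eta>0$, depending only on $v$ and $\phi$, such that
\begin{align}
\mathcal F&\ge\kappa+\E\,\mathbf 1_I(m)e(m)-o(1),\label{La}\\
\int_0^t(\mathcal F-\eta\mathcal S)&\ge\int_0^t\E\,\mathbf 1_I(m)\big(e(m)+\eta\,\wp(m)\dv u(X)\big)-o(1).\label{Lb}
\end{align}
\end{lemma}

\begin{proof}
We begin with \eqref{Lb}. Choose $\eta$ so small that $M\ge\frac12$ and $\tilde v\ge0$. We have
\[
\mathcal F-\eta\mathcal S=\av{D_1\Psi,M(x_1)D_1\Psi}+\av{\Q(S)-\eta\mathcal T(S)}.
\]
Write the kinetic term by \eqref{basic} with $h=\chi^2$, and replace $M(x_j)$ by $M(X)$ at the cost $O(\ell/L)$. Then apply \eqref{bessel} to $\Xi_j=M(X)^{1/2}D_j\Psi$. For the potential term use \eqref{P1}. Both integrands are nonnegative, so everything beyond the thresholds can be discarded:
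\begin{equation}\label{discard}
\mathcal F-\eta\mathcal S\ge\int_{\mathcal P}\II{\theta w\big(m^{-1}\bar z\cdot Mz+\tfrac12\tilde v\,s^2|\Psi|^2\big)}\,d'p-o(1).
\end{equation}

Write $\omega=\omega_m(p)$, and let $\xi=\varepsilon_m(p)/p^2$ and $\tilde z=z+\xi ps\Psi$. Then
\[
\xi^2+\xi=\frac{m\hv}{2p^2},\qquad 1+2\xi=\frac\omega{p^2}.
\]
We write $\equiv$ for equality up to multiples of $\mathsf V$ and of the components of $\mathsf U$, with coefficients as in Lemma~\ref{key}. For any real symmetric matrix $M'$, expanding the square gives
\begin{equation}\label{square}
\bar z\cdot M'z=\bar{\tilde z}\cdot M'\tilde z+m\,(p\cdot M'p)\Big(\xi-\frac{\hv s^2}{2p^2}\Big)|\Psi|^2-\xi\,M'p\cdot\mathsf U .
\end{equation}
Insert this with $M'=p\otimes p$ into $\mathsf V$, and eliminate $s\Re(\overline\Psi\,p\cdot z)$ by means of $\mathsf U$. The result is
\begin{equation}\label{s2}
\omega^2s^2|\Psi|^2\equiv mp^2\omega|\Psi|^2+2|p\cdot\tilde z|^2 .
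\end{equation}
Let $v_1=\tilde v-\hv\,(p\cdot Mp)/p^2$, so that $|v_1|\le C\eta\hv$. By \eqref{square} and \eqref{s2},
\[
\frac{\bar z\cdot Mz}m+\frac12\tilde v\,s^2|\Psi|^2\equiv\frac{\bar{\tilde z}\cdot M\tilde z}m+\frac{v_1|p\cdot\tilde z|^2}{\omega^2}+E|\Psi|^2,
\qquad E=\xi\,p\cdot Mp+\frac{mp^2v_1}{2\omega}.
\]
Since $p^2\hv/\omega^2\le(2m)^{-1}$, the sum of the first two terms on the right is nonnegative for small $\eta$. Since $mp^2\hv/(2\omega)\le\varepsilon_m$, we also have $0\le E\le2\varepsilon_m\le m\hv$ for small $\eta$. These conditions fix $\eta$ independently of $R,\ell,P$.

By Lemma~\ref{key}, the time integral of \eqref{discard} is at least $\int_0^t\int_{\mathcal P}\E[\theta wE]\,d'p-o(1)$. By Lemma~\ref{theta}(c), \eqref{w}, \eqref{P2} and the bounds on $E$, we may replace $\theta w$ by $\mathbf 1_I(m)$ and $\mathcal P$ by $\R^3$ in this lower bound.

It remains to integrate $E$. With $B=\nabla u(X)$ we have
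\[
E=\varepsilon_m+\eta\,(p\cdot Bp)\Big(\frac{p^2+m\hv}\omega-1\Big)+\eta\,\frac{mp^2}{2\omega}\big(Bp\cdot\nabla\hv+\hv\Tr B\big).
\]
Differentiating \eqref{e} shows that this equals $\varepsilon_m+\eta\,(Bp\cdot\nabla_p\varepsilon_m+m\,\partial_m\varepsilon_m\Tr B)$. An integration by parts in $p$ gives $\int E\,d'p=e(m)+\eta\,\wp(m)\dv u$. This proves \eqref{Lb}.

For \eqref{La} take $\eta=0$ and use $\|D_1\Psi\|^2=\kappa+\|(1-\Pi_1)D_1\Psi\|^2$. Then \eqref{discard} holds for $\mathcal F-\kappa$, with $z^>$ in place of $z$. Now $v_1=0$, so \eqref{s2} is not needed. The argument uses only the identity for $\mathsf U$, which holds at each fixed time.
\end{proof}

\subsection{Proof of the Theorems}\label{proofs}

\begin{proof}[Proof of Theorem~\ref{main}]
For $G=e$ and $G=\wp$, and all $m\ge0$,
\[
\big|\mathbf 1_I(m)G(m)-G(n)-G'(n)(m-n)\big|\le C(m-n)\tanh(m-n).
\]
On $I$ this is Taylor's theorem, and outside $I$ we have $|m-n|\ge\frac12\min n$. By \eqref{mm}, the expectation of the right side is $C\mathcal G+o_N(1)$. For smooth $b$ we also have $\E\,b(X)(m-n)=\av{\int b\,d(\mu-n)}+o_N(1)$. Lemma~\ref{lower} therefore gives
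\begin{equation}\label{close}
\kappa+\mathcal M\le\mathcal R+C\mathcal G+o(1),\qquad
\eta\int_0^t(\mathcal S+\mathcal L_\wp)\le\int_0^t(\mathcal R+C\mathcal G)+o(1).
\end{equation}
Let $\mathcal R_+=\max(\mathcal R,0)$. Lemma~\ref{derivative} and \eqref{close} imply
\[
\mathcal R_+(t)\le C\int_0^t(\mathcal R_++\mathcal G)+o(1).
\]
Fix $r$ in Lemma~\ref{density} so small that the term $Cr\kappa$ can be absorbed in the first inequality of \eqref{close}. Then $\kappa\le2\mathcal R_++C\int_0^t\kappa+o(1)$. Altogether,
\[
(\mathcal R_++\kappa)(t)\le C\int_0^t(\mathcal R_++\kappa)+o(1).
\]
Neither $C$ nor $\mathcal R_++\kappa$ depends on $R,\ell,P$. Gronwall's lemma and the limits \eqref{order} give $\sup_t\kappa\to0$. The theorem follows from Lemma~\ref{density} and the standard bound $\Tr|\gamma_N^t-|\phi_t\rangle\langle\phi_t||\le C\|q_1^\phi\Psi\|$.
\end{proof}

The initial states are Bogoliubov trial states, similar to those of Solovej \cite{Solovej}. We use the excitation map of \cite{LNSS} to fix the particle number.

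\begin{proof}[Proof of Proposition~\ref{trial}]
Write $\phi=\phi_0$, $n=|\phi|^2$ and $\vartheta=\phi/|\phi|$. Choose a real unit vector $\mathbf a\in\mathbb C^\Sigma$ with $\av{\mathbf a,\sigma\mathbf a}=0$, and let $\mathbf b=\sigma\mathbf a$. By \eqref{sigma}, $\mathbf a$ and $\mathbf b$ are orthonormal and $\sigma\mathbf b=\mathbf a+\tau\mathbf b$. We write $b,b^*$ and $\mathcal N$ for the annihilation, creation and number operators of particles in the internal state $\mathbf b$.

Let $\zeta(X,p)$ be real, smooth, even and compactly supported in $p$, and a trigonometric polynomial in $X$. Let $B$ be the operator on $L^2(\T)$ with Fourier matrix $\hat\zeta(k-k',(k+k')/(2L))$. It is real, symmetric and bounded uniformly in $L$, and it acts only on momenta $|k|\le CL$. Define
\[
\Omega_B=\exp\Big(\frac12\sum_iB_i\big(b(\vartheta e_i)^2-b^*(\vartheta e_i)^2\big)\Big)\Omega ,
\]
where $\Omega$ is the vacuum and $(B_i,e_i)$ are the eigenvalues and real orthonormal eigenfunctions of $B$. This quasi-free state has the one-body density matrix $\Gamma=\vartheta\sinh^2(B)\bar\vartheta$, and for real $h$
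\[
\|(b(\vartheta h)+b^*(\vartheta h))\Omega_B\|=\|e^{-B}h\|.
\]
At most $CL^3$ modes are squeezed, each by a bounded amount. Hence $\|(\mathcal N+1)^{j/2}\Omega_B\|\le C_jL^{3j/2}$. Also $\Gamma(x,x)\le CL^3$.

To obtain $\Psi_N^0$, restrict $\Omega_B$ to $\mathcal N\le N$, put the remaining particles into $\phi\otimes\mathbf a$, and normalize. The normalization factor tends to one. Since $L^3\ll N$, the state is condensed in $\phi$. Its kinetic energy per particle is at most $\|\nabla\phi\|^2+(1+o_N(1))N^{-1}\Tr(-\Delta\Gamma)$.

Let $h$ be $\cos(k\cdot x)$ or $\sin(k\cdot x)$. On the excitation vector, $\sum_j\sigma_jh(x_j)$ acts as
\[
\sqrt{N-\mathcal N}\,b(h\phi)+b^*(h\phi)\sqrt{N-\mathcal N}+\tau\,d\Gamma_{\mathbf b}(h),
\]
plus a term that turns a $\mathbf b$-particle into an excited $\mathbf a$-particle. That term has norm $O(L^{3/2})$. The first two terms differ from $\sqrt N(b(h\phi)+b^*(h\phi))\Omega_B$ by at most
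\[
CN^{-1/2}\|(\mathcal N+1)^{3/2}\Omega_B\|=O(L^2)=o(\sqrt N).
\]
By Wick's theorem, $\|d\Gamma_{\mathbf b}(h)\Omega_B\|^2\le|\Tr h\Gamma|^2+CL^3$. By Parseval's identity, the sum of $|\Tr h\Gamma|^2$ over all $k$ is $O(L^6)$. Summing over $k$ with the weights $(2NL^3)^{-1}\hv(k/L)$ yields
\[
\av{\Q(S)}=\tfrac12L^{-3}\Tr\big(|\phi|\mathsf v|\phi|\,e^{-2B}\big)+o_N(1).
\]
Similarly, $\|(\hat\mu(k)-\hat n(k))\Psi_N^0\|\le CN^{-1}(L^3+\sqrt N)\le CL^{-2}$. Hence $\av{\Q(\mu-n)}\le C/L$, and $\av{\Q(\mu)}\to\frac g2\int n^2$.

Expand $\sinh^2B$ and $e^{-2B}$ in powers of $B$. In the Fourier basis, the trace of each term is a Riemann sum in $k/L$, up to errors that vanish as $L\to\infty$. The series converge uniformly in $L$ after division by $L^3$. We obtain
\[
\limsup_{N\to\infty}\frac{\av{H_N}}N\le\int|\nabla\phi|^2+\frac{\lambda g}2\int n^2+\iint\Big(p^2\sinh^2\zeta+\frac12n\hv\,e^{-2\zeta}\Big)d'p\,dX .
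\]
The last integrand is convex in $\zeta$. Its minimum is $\varepsilon_n(p)$, attained at $e^{2\zeta}=\omega_n(p)/p^2$. Cutting off this minimizer at small and large $p$, and approximating it uniformly, brings the right side arbitrarily close to $\mathcal E(\phi)$. A diagonal sequence is well prepared.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{droplet}]
Let $G(x)=\sqrt{1+2x}-1-x+x^2/2$. The energy density \eqref{e} for $\hv_b$ is
\[
e_b(m)=\frac m2\int\hv_b\,d'p-\frac{m^2}4\int\frac{\hv_b^2}{p^2}\,d'p+r_b(m),\qquad
r_b(m)=\frac12\int p^2\,G\Big(\frac{m\hv_b}{p^2}\Big)d'p .
\]
For $\Re x\ge0$ we have $|G(x)|\le C\min(|x|^2,|x|^3)$. By dominated convergence, locally uniformly in the half plane $\Re m>0$,
\[
r_b(m)\longrightarrow\frac{(gm)^{5/2}}{4\pi^2}\int_0^\infty p^4G(p^{-2})\,dp=\frac{2\sqrt2}{15\pi^2}(gm)^{5/2}\qquad(b\to0).
\]
The functions $r_b$ are holomorphic, so their derivatives converge as well.

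The term of $e_b$ that is linear in $m$ only changes the phase of the solution. After removing it and using \eqref{tuning}, equation \eqref{NLS} becomes
\[
i\partial_t\phi^b=-\Delta\phi^b+\delta|\phi^b|^2\phi^b+r_b'(|\phi^b|^2)\phi^b,\qquad\phi_0^b=\phi_0 .
\]
The nonlinearity converges to that of \eqref{petrov}, with all derivatives, on compact subsets of $\mathbb C\setminus\{0\}$. Recall that $H^2(\T)$ is an algebra embedded in $L^\infty$. As long as $\|\phi^b_t-\phi_t\|_{H^2}$ stays below a small constant, $|\phi^b|$ is therefore bounded away from zero, and Duhamel's formula and Gronwall's lemma bound this norm by a quantity that vanishes as $b\to0$.

By continuity, for small $b$ the solution $\phi^b$ exists on $[0,T]$ and has no zeros, and $\phi^b\to\phi$ in $C([0,T];H^2)$. It is smooth by persistence of regularity. Theorem~\ref{main} applies for each such $b$, and the triangle inequality finishes the proof.
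\end{proof}

\end{document}
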